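\documentclass[twoside,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Av}{\mathbb A}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\ee}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\ve}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Local Marchenko-Pastur law under finite variance]{The Exact Exponential Rate in the Local Marchenko-Pastur Law at the Hard Edge, under Finite Variance}
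\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $X_N^*X_N$, where $\sqrt N X_N$ is a square matrix of i.i.d.\ real or complex entries with mean zero and variance one. Nothing else is assumed about their law. We show that the Marchenko-Pastur law holds, up to the hard edge, on windows containing $k\to\infty$ eigenvalues, and that it fails with probability at most $Ce^{-ck^2}$ plus the probability that the global law fails. For $1\ll k\lesssim\sqrt N$ we find the exact constant in the exponent and prove a large deviation principle for the local density of states, with a rate function that does not depend on the law of the entries. For larger $k\ll N$ the principle holds if and only if the global law fails with probability superexponentially small in $k^2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X=(x_{ij})$ be an $N\times N$ matrix with independent entries. In the real case ($\beta=1$) the entries have law $\nu$. In the complex case ($\beta=2$) their real and imaginary parts are independent with law $\nu$. The law $\nu$ does not depend on $N$, and our only assumption is
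\begin{equation}\label{e:ass}
\E x_{ij}=0,\qquad \E|x_{ij}|^2=1 .
\end{equation}
Put $X_N=X/\sqrt N$ and let $s_1\le\dots\le s_N$ be the eigenvalues of $X_N^*X_N$. Their empirical distribution converges to the law of Marchenko and Pastur \cite{MP}, with density
\[
\rho(E)=\frac1{2\pi}\sqrt{\frac{4-E}{E}},\qquad 0<E\le4 .
\]
In other words, the Kolmogorov distance $\K_N$ between the two distributions tends to zero in probability. We call this the global law. A local law compares the Stieltjes transforms
\[
\Delta_N(\theta)=\frac1N\sum_{j=1}^N\frac1{s_j-\theta},\qquad \Delta(\theta)=\int\frac{\rho(x)\,dx}{x-\theta}
\]
at points $\theta=E+i\eta$ close to the real axis. The number of eigenvalues resolved at $\theta$ is of order
\begin{equation}\label{e:k}
k=N\Im\sqrt\theta ,
\end{equation}
where the root lies in the upper half plane $\C^+$. For $\eta\le E$, $k$ is comparable to $N\eta/\sqrt E$.

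\bigskip

Cacciapuoti, Maltsev and Schlein \cite[Theorem 2]{CMS} proved a local law up to the hard edge $E=0$. For subgaussian entries with a bounded density, $E\le4-\kappa$, $\eta<\kappa E$ and $N\eta/\sqrt E\ge(\log N)^b$ with $b>4$, they showed that
\begin{equation}\label{e:CMS}
\PP\Big(|\Delta_N(\theta)-\Delta(\theta)|\ge\frac{\ve}{\sqrt E}\Big)\le e^{-c\ve\sqrt k}+e^{-c(\log N)^{b/4}} .
\end{equation}
Related results are in \cite{BYY,AEK}. Kafetzopoulos and Maltsev \cite{KM} removed the logarithms and obtained the optimal size of the error, with tail bounds of the form $(Cq)^{cq^2}t^{-q}$, for entries with four moments truncated at $N^{1/4}$. For Wigner matrices, local laws are known under four moments \cite{GNT} and, in the bulk, under $2+\ve$ moments with exceptional probability $N^{-c\log\log N}$ \cite{Agg}. Under a second moment and an anti-concentration assumption, Fernandez and Polavarapu \cite{FP}, extending \cite{Wei}, proved $\PP(s_k\ge Ck^2/N^2)\le e^{-ck}$.

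For Gaussian entries the probability of such events is $e^{-ck^2}$ \cite{Sz}, and the global spectral measure satisfies a large deviation principle governed by the logarithmic energy \cite{BAG,HP}. Local results of this type are available for $\beta$-ensembles and their limits \cite{BMP,HV}. For Wigner matrices, Gaussian tails of individual eigenvalues were obtained in \cite{BLZ}, down to polynomially small probabilities. If the entries have tails heavier than Gaussian, global deviations are caused by large entries and occur at a speed slower than $N^2$ \cite{BC,Gr}. We show that, on the exponential scale, large entries can disturb the local law only by disturbing the global one.

\bigskip

Our first result removes from \eqref{e:CMS} the subgaussian decay, the bounded density and the logarithms, and it replaces $\sqrt k$ by $k^2$.

\begin{theorem}\label{t:law}
Assume \eqref{e:ass}. Let $0<\kappa<1$ and $0<\ve<\sqrt\kappa/8$. There are $C,\delta>0$, depending on $\kappa,\ve,\nu$, such that for all $N$ and all $\theta=E+i\eta$ with $E\le4-\kappa$ and $\eta>0$,
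\[
\PP\Big(|\Delta_N(\theta)-\Delta(\theta)|\ge\frac{\ve}{\sqrt{|\theta|}}\Big)\le Ce^{-3\ve^2k^2}+\PP(\K_N>\delta),
\]
with $k$ as in \eqref{e:k}. The last term is $O(e^{-LN})$ for every $L$.
\end{theorem}

The second term is negligible if the sequence $k=k_N$ satisfies
\begin{equation}\label{e:G}
\lim_{N\to\infty}k^{-2}\log\PP(\K_N>\delta)=-\infty\qquad\text{for every }\delta>0 .
\end{equation}
This is always the case for $k=O(\sqrt N)$. Under \eqref{e:G} we can compute the exponent.

\begin{theorem}\label{t:rate}
Assume \eqref{e:ass} and let $\kappa,\ve$ be as above. Let $\theta=\theta_N\in\C^+$ satisfy $E\le4-\kappa$, $k\to\infty$, $k/N\to0$ and \eqref{e:G}. Then
\[
\PP\Big(|\Delta_N(\theta)-\Delta(\theta)|\ge\frac{\ve}{\sqrt{|\theta|}}\Big)
=\exp\Big(-\frac{8\beta+o(1)}{1+\sin^2(\frac12\arg\theta)}\,\ve^2k^2\Big).
\]
If $E>0$ and $\eta/E\to0$, the right side is $\exp(-(2\beta+o(1))\ve^2N^2\eta^2/E)$.
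\end{theorem}

We turn to the density of states, which is best described through the singular values. Let $k\to\infty$, $h=k/N\to0$, and $u_N\to u\in[0,2)$. We consider two cases, the hard edge itself and all energies away from it:
\[
\text{(H)}\quad u_N=0,\ \ \gamma=\beta/4;\qquad\qquad
\text{(B)}\quad u_N/h\to\infty,\ \ \gamma=\beta/2 .
\]
The local density of states and its typical value are
\[
\mu_N=\frac1k\sum_{j=1}^N\sum_\pm\delta_{(\pm\sqrt{s_j}-u_N)/h},\qquad \varrho=\frac{\sqrt{4-u^2}}{\pi},
\]
and we identify $\varrho$ with the measure $\varrho\,dx$. Let $\mathcal M$ be the space of positive measures $\mu$ on $\R$ for which $\mu/(1+x^2)$ is finite, with the topology of weak convergence of $\mu/(1+x^2)$. In case (H) we keep only the even measures. Let $\F_0$ be the real span of the Poisson kernels $p_\zeta(x)=\Im(x-\zeta)^{-1}$, $\zeta\in\C^+$. With $\hat f(\xi)=\int e^{i\xi x}f(x)dx$, set
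\begin{equation}\label{e:I}
D(f)=\frac1{\pi^2}\int_0^\infty\xi|\hat f(\xi)|^2d\xi,\qquad
I(\mu)=\sup_{f\in\F_0}\Big\{\int f\,d(\mu-\varrho)-\frac{D(f)}{4\gamma}\Big\}.
\end{equation}
Thus $I(\mu)$ is $\gamma$ times the logarithmic energy of $\mu-\varrho$, written in dual form.

\begin{theorem}\label{t:ldp}
Assume \eqref{e:ass}, and either {\rm(H)} or {\rm(B)}. For every open $O\subset\mathcal M$, every closed $\mathcal C\subset\mathcal M$ and every $\delta>0$,
\begin{align*}
\liminf_{N\to\infty}k^{-2}\log\PP(\mu_N\in O,\ \K_N\le\delta)&\ge-\inf_OI,\\
\lim_{\delta'\downarrow0}\,\limsup_{N\to\infty}k^{-2}\log\PP(\mu_N\in\mathcal C,\ \K_N\le\delta')&\le-\inf_{\mathcal C}I .
\end{align*}
\end{theorem}

Condition \eqref{e:G} is not assumed here, so Theorem \ref{t:ldp} covers all scales $1\ll k\ll N$. The last theorem says exactly when the restriction on $\K_N$ can be dropped.

\begin{theorem}[Range of universality]\label{t:range}
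Assume \eqref{e:ass}, and let $k\to\infty$, $k/N\to0$. The measures $\mu_N$ satisfy the large deviation principle with speed $k^2$ and rate function $I$, for all sequences $u_N$ of type {\rm(H)} or {\rm(B)}, if and only if \eqref{e:G} holds. Each of the following implies \eqref{e:G}:
\begin{itemize}
\item[(a)] $k=O(\sqrt N)$;
\item[(b)] $\E|x_{11}|^q<\infty$ for some $q>2$, and $k=o(\sqrt{N\log N})$;
\item[(c)] $\E e^{c|x_{11}|^a}<\infty$ for some $c>0$, $0<a\le2$, and $k=o(N^{1/2+a/4})$.
\end{itemize}
Conversely, \eqref{e:G} implies
\begin{equation}\label{e:nec}
\frac N{k^2}\log\big(N\,\PP(|x_{11}|>5\sqrt N)\big)\to-\infty .
\end{equation}
\end{theorem}

By \eqref{e:nec}, range (b) is optimal for power law tails and range (c) is optimal for tails $e^{-ct^a}$. Range (a) is optimal under \eqref{e:ass}. Indeed, if $k^2/N\ge j$ at $N=N_j$, then \eqref{e:nec} fails for a law with atoms of mass $c2^{-j}/N_j$ at $\pm6\sqrt{N_j}$.

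As an illustration, we check at the end of Section \ref{s:ldp} that under \eqref{e:G}
\begin{equation}\label{e:s1}
\limsup_{N\to\infty}k^{-2}\log\PP(s_1\ge k^2/N^2)\le-\beta/2 .
\end{equation}
For complex Gaussian entries this probability equals $e^{-k^2}$ \cite{Ed}. We do not prove the matching lower bound in \eqref{e:s1}, and we do not treat the soft edge $E=4$.

\bigskip

The proof starts by conditioning on the entries larger than a constant $T$. The matrix becomes a deterministic matrix plus one with bounded entries (Section \ref{s:freeze}). Conditioning on large entries was used for local laws in \cite{Agg}, and viewing them as a free perturbation is the idea of \cite{BC}. We then tilt the conditional law by a linear statistic of strength $k^2$ and derive a self-consistent equation under the tilted measure (Sections \ref{s:ibp}--\ref{s:tilt}). For log-gases this is Johansson's method \cite{Jo}; see \cite{BH} for a recent use of local loop equations in universality. Here we integrate by parts in the entries, as in \cite{KKP}. The higher cumulants disappear because most columns of the resolvent are incompressible in the sense of \cite{RV08}, with a probability high enough to survive the tilt. The limit $T\to\infty$ is taken last.

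\section{Basic definitions and results}

Throughout, $N$ may run along a subsequence. Unless stated otherwise, $k$, $h$ and $u_N$ are as in Theorem \ref{t:ldp}. We write $\|\cdot\|$ and $\|\cdot\|_2$ for the operator and Hilbert-Schmidt norms, and $\ee_j$ for the coordinate vectors. A \emph{line} of a matrix is a row or a column. A number is \emph{dyadic} if it equals $2^{-n}$ for an integer $n\ge0$.

\subsection{Linearization}
Let
\[
H=\begin{pmatrix}0&X_N\\X_N^*&0\end{pmatrix},\qquad G(z)=(H-z)^{-1},\qquad\langle R\rangle=\frac1{2N}\Tr R .
\]
Then $m_N(z)=\langle G(z)\rangle=z\Delta_N(z^2)$, and both diagonal blocks of $G(z)$ have trace $Nm_N(z)$. The function $m(z)=z\Delta(z^2)$ is the Stieltjes transform of the semicircle law, so $m=-1/(z+m)$ and $|m|\le1$. We have $|m_N(z)-m(z)|\le\pi\K_N/\Im z$. Fix $0<c_*<1$ such that $\Im m(x+iy)\ge c_*$ for $x$ near $u$ and $0\le y\le1$. In local coordinates we write
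\[
G_\zeta=G(u_N+h\zeta),\qquad M_N(\zeta)=\langle G_\zeta\rangle=\frac12\int\frac{d\mu_N(x)}{x-\zeta},\qquad M_N^*=\sup_{y\ge1}|M_N(iy)| .
\]

We use three standard facts. The first is the Ward identity
\[
|G\ee_j|^2=|G^*\ee_j|^2=\Im G_{jj}/\Im z .
\]
Second, $g=G_{jj}$ and $g=m_N$ satisfy $|g'|\le\Im g/\Im z$. Hence $y|g(x+iy)|$ and $y\Im g(x+iy)$ increase with $y$, and $|g|$ and $\Im g$ change by bounded factors over bounded hyperbolic distances. Third, a perturbation of $H$ of rank $r$ changes $\langle BG(z)\rangle$ by at most $Cr\|B\|/(N\Im z)$.

\subsection{The limiting equation}
Let $\F\supset\F_0$ consist of the finite sums
\[
f(x)=\Im\sum_n\frac{t_n}{x-\zeta_n},\qquad t_n\in\C,\ \zeta_n\in\C^+ .
\]
For such $f$, and for a function $M$ on $\C^+$, define
\[
\Psi_f(\zeta)=-i\sum_n\frac{\bar t_n}{(\zeta-\bar\zeta_n)^2},\quad M_f=m(u)+\frac{\Psi_f}{4\gamma},\quad
\ell_f(M)=2\Im\sum_nt_n\big(M(\zeta_n)-m(u)\big).
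\]
On $\R$ we have $\Re\Psi_f=f'$. Since $\hat f(\xi)=\pi\sum t_ne^{i\xi\zeta_n}$ for $\xi>0$, the bilinear form of $D$ is $D(f,g)=\Im\sum t_n\Psi_g(\zeta_n)$. In particular
\begin{equation}\label{e:D}
\ell_f(M_f)=\frac{D(f)}{2\gamma},\qquad D(f,p_\zeta)=\Im\Psi_f(\zeta),\qquad D(p_\zeta)=\frac1{4(\Im\zeta)^2}.
\end{equation}
For $f\in\F_0$ we have $\ell_f(M_N)=\int f\,d(\mu_N-\varrho)$. We call $f$ \emph{admissible} if $\Im M_f>0$ on $\R$ and, in case (H), $f$ is even. Then $sf$ is admissible for $0\le s\le1$.

Write $f(x)=\sum_ac_a/(x-\omega_a)$, where the terms come in conjugate pairs. For $M$ analytic on $\C^+$, extended by $M(\bar\omega)=\overline{M(\omega)}$, put
\[
\cL_fM(\zeta)=-\sum_ac_a\,\partial_\omega\frac{M(\zeta)-M(\omega)}{\zeta-\omega}\Big|_{\omega=\omega_a}.
\]
By partial fractions, $\cL_fM_N(\zeta)=\frac12\int f'(x)(x-\zeta)^{-1}d\mu_N(x)$.

\begin{lemma}\label{l:uniq}
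Let $f$ be admissible. If $M$ is analytic on $\C^+$, $\Im M\ge0$, and
\begin{equation}\label{e:loop}
1+(u+M)M-\frac1{2\gamma}\cL_fM=0,
\end{equation}
then $M=M_f$.
\end{lemma}

\begin{proof}
We have $\cL_fM=f'M+r$, where $r$ is rational, real and finite on $\R$, and zero at infinity. So $U=2M+u-f'/(2\gamma)$ satisfies
\[
U^2=\big(u-f'/(2\gamma)\big)^2-4+2r/\gamma .
\]
The right side is rational, real and finite on $\R$, and equals $u^2-4<0$ at infinity. Hence $M$ extends continuously to $\R$ and analytically to infinity, and $M(\infty)=m(u)$ because $\Im M\ge0$. At each real point $U$ is real or purely imaginary, and near infinity it is purely imaginary.

Let $g=M-M_f$. On $\R$ we have $2\Re M_f+u-f'/(2\gamma)=0$ and $\Im M_f>0$. So at each real point either $\Re g=0$ or $\Im g<0$, and $g(\infty)=0$. Suppose that $g\not\equiv0$. Then $g(\C^+)$ is open and bounded, and its boundary avoids the two open upper quadrants. These are connected and unbounded, so $g(\C^+)$ avoids them too, and $\Im g\le0$ on $\C^+$. Near infinity, however, $g(\zeta)=ic\zeta^{-n}(1+o(1))$ with $c\in\R\setminus\{0\}$ and $n\ge1$. The imaginary part of this expression takes both signs in $\C^+$, a contradiction.
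\end{proof}

\subsection{Probabilistic tools}
We need a small ball estimate \cite[Corollary 2.4]{RV13} and the exponential Efron-Stein inequality \cite[Theorem 2]{BLM}. The former applies to complex entries after identifying $\C$ with $\R^2$.

\begin{proposition}\label{p:RV}
Let $Y$ have independent real coordinates with mean zero and variance one, bounded by $K$. For every matrix $B$ and vector $a$,
\[
\PP\big(|BY-a|<\tfrac12\|B\|_2\big)\le2\exp\big(-c_K\|B\|_2^2/\|B\|^2\big).
\]
\end{proposition}

\begin{proposition}\label{p:BLM}
Let $Z$ be a bounded real function of independent variables. Let $Z_i'$ be obtained by resampling the $i$-th one, and let $\mathcal V=\sum_i\E'(Z-Z_i')^2$, where $\E'$ integrates the new variables only. Then $\E e^{\lambda(Z-\E Z)}\le\E e^{2\lambda^2\mathcal V}$ for $\lambda>0$.
\end{proposition}

\begin{lemma}\label{l:ibp}
Let $y$ have mean zero, variance $v$ and values in $[-2T,2T]$. Let $\E_F$ be the expectation under its law reweighted by $e^{F(y)}$. For $F,\varphi\in C^2$, with supremum norms on $[-2T,2T]$,
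\begin{multline*}
|\E_F[y\varphi-v\varphi'-v\varphi F']|\\
\le C_T\big(\|\varphi\|\min(\|F'\|,\|F'\|^2+\|F''\|)+\|\varphi'\|\|F'\|+\|\varphi''\|\big).
\end{multline*}
\end{lemma}

\begin{proof}
We have $\E_Fy=O(\|F'\|)$, $\E_Fy^2=v+O(\|F'\|)$ and $\E_F(y-vF')=O(\|F'\|^2+\|F''\|)$. This follows by expanding $e^{F(y)-F(0)}$ if $\|F'\|\le1$, and is trivial otherwise. Now expand $\varphi$ at zero.
\end{proof}

\section{Conditioning on the large entries}\label{s:freeze}

Fix a large $T$. Call an entry of $X$ \emph{frozen} if its real or imaginary part exceeds $T$ in absolute value. Let $p$ be the probability of this event, and let $v_T$ be the variance of an entry conditioned not to be frozen. Put
\[
p_T=2p+T^{-3},\qquad\sigma^2=(1-p)v_T\le1,\qquad\varsigma^2=1-\sigma^2 .
\]
By \eqref{e:ass},
\begin{equation}\label{e:pT}
T^2p_T\to0,\qquad v_T\to1,\qquad\varsigma\to0\qquad(T\to\infty).
\end{equation}
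Call a line \emph{heavy} if it has more than $p_TN$ frozen entries. Let $\widetilde X$ be obtained from $X$ by replacing the frozen entries in heavy lines with independent unfrozen ones. Set
\begin{equation}\label{e:r}
r_N=\lceil k\sqrt h+\sqrt k\,\rceil,\qquad\text{so that}\qquad r_N\to\infty,\quad r_N/k\to0,\quad r_NN/k^2\to\infty .
\end{equation}
Let $\Omega$ be the event that there are at most $r_N$ heavy lines, and that the matrix with entries $\one(x_{ij}\text{ frozen})-p$ has norm at most $\sqrt{r_NN}$. Hoeffding's inequality, with a union bound over sets of rows or columns and over a net of the sphere, gives $\PP(\Omega^c)\le e^{-cr_NN}$ for large $N$. On $\Omega$ the rank of $X-\widetilde X$ is at most $r_N$.

Condition on the positions and values of the frozen entries of $X$, in such a way that $\Omega$ holds. \emph{Until the end of Section \ref{s:tilt}, $\PP$ is this conditional law and $H$ is the linearization of $\widetilde X$.} Then
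\[
H=A+W,\qquad A=\E H,\qquad W=N^{-1/2}\sum_\al y_\al V_\al .
\]
Each index $\al$ belongs to a pair $j\le N<l$. The matrix $V_\al$ is $\ee_j\ee_l^*+\ee_l\ee_j^*$ or, in the complex case only, $i(\ee_j\ee_l^*-\ee_l\ee_j^*)$. The $y_\al$ are independent, real, centered and bounded by $2T$. Their variance $v_\al$ is zero if the entry of $\widetilde X$ is frozen, and $v_T/\beta$ otherwise.

For $1\le j\le2N$ let $Z_j$ be the set of indices forming a frozen pair with $j$. Let $\Sigma(z)$ be the diagonal matrix with entries
\[
\Sigma_j(z)=v_T\Big(m_N(z)-\frac1N\sum_{l\in Z_j}G_{ll}(z)\Big).
\]
Unfreezing changes the indicator matrix of frozen entries by at most $\sqrt{r_NN}$ in norm. Therefore
\begin{equation}\label{e:R1}
|Z_j|\le p_TN,\qquad \|\Sigma-\sigma^2m_N\|_2^2\le C\,\frac{r_N}{N}\sum_l|G_{ll}|^2 .
\end{equation}
Let $m_A(w)=\langle(A-w)^{-1}\rangle$. Let $\widetilde m$ be the Stieltjes transform of the semicircle law of variance $\varsigma^2$, so that $\widetilde m=-1/(w+\varsigma^2\widetilde m)$. A sequence of conditionings in $\Omega$ is \emph{regular} if $m_A\to\widetilde m$ on $\C^+$.

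In Sections \ref{s:freeze}--\ref{s:tilt}, $T$ is large, and $N$ is large depending on $T$ and on the sequence of conditionings. Constants $C,c$ may depend on $T$, but not on the sequence. Constants $C',c'$ depend on neither.

\begin{lemma}\label{l:conc}
Fix $z\in\C^+$. For every deterministic orthogonal projection $P$ of rank $r\ge1$ and every $0<\ve\le1$,
\[
\PP\big(|\Tr PG(z)-\E\Tr PG(z)|\ge\ve r\big)\le8\exp(-c'\ve^2rN/T^2),\qquad c'=c'(z).
\]
\end{lemma}

\begin{proof}
Let $Z$ be one of $\pm\Re\Tr PG$, $\pm\Im\Tr PG$. Put $R=GPG$, so $\|R\|\le C'$ and $\|R\|_2^2\le C'r$. If the $(j,l)$ entry of $\sqrt NW$ changes by $\xi$, with $|\xi|\le6T$, the resolvent expansion in the block $\{j,l\}$ shows that $Z$ changes by at most
\[
\frac{C'|\xi|}{\sqrt N}(|R_{jl}|+|R_{lj}|)+\frac{C'|\xi|^2}{N}(|R_{jj}|+|R_{ll}|).
\]
Let $n_j=N|W\ee_j|^2$. When this entry is resampled, $\E'|\xi|^4\le C'T^2(1+N|W_{jl}|^2)$. Hence
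\[
\mathcal V\le C'T^2\Big(\frac rN+\frac1{N^2}\sum_j(n_j-4N)_+\Big).
\]
The entries of $\sqrt NW$ are bounded by $3T$ and have variance at most $3/2$. For $a=1/(9T^2)$ this gives $\E e^{an_j}\le e^{3aN}$, and so $\E e^{a(n_j-4N)_+}\le1+e^{-aN}$. The $n_j$ with $j\le N$ are independent, and so are those with $j>N$. By Cauchy-Schwarz, $\E\exp(\frac a2\sum_j(n_j-4N)_+)\le2$. Proposition \ref{p:BLM} now gives
\[
\E e^{\lambda(Z-\E Z)}\le2e^{C'\lambda^2T^2r/N}\qquad\text{for }0<\lambda\le c'N/T^2 .
\]
Take for $\lambda$ a small multiple of $\ve N/T^2$.
\end{proof}

The next lemma contains a form of Pastur's equation \cite{Pa}.

\begin{lemma}\label{l:mean}
A sequence of conditionings in $\Omega$ is regular if and only if $\E m_N\to m$ on $\C^+$. In that case $\limsup_N\|\E G(u+iy)\|\le2/c_*$ for every dyadic $y$.
\end{lemma}

\begin{proof}
Fix $z$ and unit vectors $a,b$. Apply Lemma \ref{l:ibp} with $F=0$ to each term of $a^*WGb$. The second derivatives contribute at most
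\[
CN^{-3/2}\,\E\sum_{j,l}(|a_j|+|a_l|)(|(Gb)_j|+|(Gb)_l|)\le CN^{-1/2}.
\]
The first derivatives give $-\E\,a^*\Sigma Gb$, plus terms with an off-diagonal entry of $G$ whose sum is $O(\|G\|_2/N)=O(N^{-1/2})$. By Lemma \ref{l:conc} and a union bound, $\E\|\Sigma-\E\Sigma\|\to0$. Since $(A+W-z)G=1$,
\begin{equation}\label{e:mde}
\|\E G-(A-z-\E\Sigma)^{-1}\|\to0 .
\end{equation}
Taking the trace and using \eqref{e:R1}, we get $\E m_N=m_A(z+\sigma^2\E m_N)+o(1)$.

If $m_A\to\widetilde m$, every limit $M$ of $\E m_N(z)$ satisfies $M=\widetilde m(z+\sigma^2M)$. Hence $M=-1/(z+M)$ and $M=m(z)$. Conversely, suppose that $\E m_N\to m$. Then $m_A(w)\to m(z)=\widetilde m(w)$ on the open set of points $w=z+\sigma^2m(z)$, and so on $\C^+$ by Vitali's theorem.

For the last claim we halve $y$ repeatedly. Suppose that $\max_l\E\Im G_{ll}(u+iy)\le4/c_*+o(1)$. This is trivial for $y=1$, and for $y<1$ it follows by monotonicity from the claim at $2y$. Then
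\[
\Im\E\Sigma_j\ge v_T(c_*-4p_T/c_*)-o(1)\ge c_*/2
\]
for all $j$, and \eqref{e:mde} gives the claim at $y$.
\end{proof}

From here to the end of Section \ref{s:tilt} the sequence is regular.

\begin{lemma}[Delocalization]\label{l:del}
For $\ve>0$ there are $\eta_0,c_\ve'>0$, independent of $T$, with the following property. Let $P_1,\dots,P_n$ be deterministic orthogonal projections with
\[
\log n+\max_i\operatorname{rank}P_i\le c_\ve'N/T^2 ,
\]
and let $\Pi=\one(|H-u|\le\eta_0)$. For every integer $r\ge1$, with probability at least $1-e^{-crN}$, all matrices $R$ satisfy
\begin{equation}\label{e:del}
\Big(\sum_j\max_i|P_iR\ee_j|^2\Big)^{1/2}\le\ve\|R\|_2+\sqrt r\,\|R\|+\|(1-\Pi)R\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
Take a $\frac12$-net of the unit sphere in the range of each $P_i$. Their union has at most $\exp(4c_\ve'N/T^2)$ points. Start with $V=\{0\}$, and let $P_V$ denote the projection onto $V$. As long as some net point $b$ has $|(\Pi-P_V)b|>\ve/2$, add $\Pi b$ to $V$. If this stops in fewer than $r$ steps, then $\|P_i(\Pi-P_V)\|\le\ve$ for all $i$. In that case \eqref{e:del} follows from $1=(\Pi-P_V)+P_V+(1-\Pi)$.

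Otherwise let $P$ project onto the span of the first $r$ selected points. At each step $\Pi-P_V$ annihilates the points selected earlier. So these $r$ points are linearly independent, and the orthonormal vectors $b'$ obtained from them by Gram-Schmidt satisfy $|\Pi b'|>\ve/2$. Thus
\[
\ve^2r/4<\Tr P\Pi\le2\eta_0\Im\Tr PG(u+i\eta_0).
\]
Choose a dyadic $\eta_0$ with $2\eta_0(3/c_*+1)\le\ve^2/4$. For each fixed $P$, Lemmas \ref{l:conc} and \ref{l:mean} bound the probability of the last inequality by $8\exp(-c'rN/T^2)$. There are at most $\exp(4c_\ve'rN/T^2)$ choices of $P$, so it suffices to take $c_\ve'=c'/8$.
\end{proof}

If $\log n$ and the ranks are $o(N)$, the lemma applies with any $\ve$. By \eqref{e:pT} and \eqref{e:R1}, it also applies to the coordinate projections $P_{Z_j}$, with some $\ve=\ve_T>0$ such that $\ve_T\to0$ as $T\to\infty$. This is why we needed the exact power $T^{-2}$ in Lemma \ref{l:conc}.

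\section{Integration by parts on small scales}\label{s:ibp}

This section does not use $h\to0$. Its estimates hold uniformly when $k$ is replaced by any number in $[k,N]$, with $h$ changed accordingly and $r_N$ kept fixed.

Let $h_0$ be a dyadic constant, to be chosen in Section \ref{s:apriori}. For dyadic $y$ and $z=u_N+iy$ put
\[
\xi(y)=|m_N(z)-m(z)|+\max_j\frac1N\sum_{l\in Z_j}\Im G_{ll}(z).
\]
For $L\ge1$ let $\Xi_L$ be the maximum of $\xi(y)$ over dyadic $y\in[Lh,h_0]$, or zero if there is no such $y$. Fix $L$ and let $\cR=\{\Xi_L\le c_*/2\}$.

Fix $\zeta,\zeta_1,\dots,\zeta_n\in\C^+$, and a real function $\phi$ with bounded first and second derivatives. For $0\le\tau\le1$ define
\[
F=\tau k^2\phi\big(M_N(\zeta_1),\dots,M_N(\zeta_n)\big),\qquad d\Q=\frac{e^F}{\E e^F}\,d\PP .
\]
Constants do not depend on $\tau$, and they depend on $\phi$ only through the bounds on its derivatives. Put $g_j=1+|G_{jj}(u_N+ih)|$. The proof of the next lemma uses the Schur formula in the same way as \cite[Section 3]{CMS}.

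\begin{lemma}\label{l:g}
For every $q\ge1$ and every $j$ we have $\E_\Q[\one_\cR\,g_j^q]\le C_q$.
\end{lemma}

\begin{proof}
Let $y\in[Lh,h_0]$ be dyadic and $z=u_N+iy$. Let $H^{(j)}$ be the minor without row and column $j$, let $G^{(j)}$ be its resolvent, and let $x$ be the removed column. By monotonicity and the Schur formula,
\[
g_j-1\le\frac yh|G_{jj}(z)|\le\frac{y/h}{x^*\Im G^{(j)}(z)\,x}.
\]
Condition on a value of $H^{(j)}$ that is compatible with $\cR$. On $\cR$ we have $\Im\Sigma_j(z)\ge v_Tc_*/2$. By the rank bound, the trace of $\Im G^{(j)}(z)$ over the unfrozen coordinates of $x$ is at least $cN$. Also $\|\Im G^{(j)}(z)\|\le1/y$. By Proposition \ref{p:RV}, the denominator is therefore at least $c$, except with conditional probability $2e^{-cNy}$. This holds whatever the mean of $x$ is.

Changing $x$ changes $F$ by at most $Ck$. Hence
\[
\Q(\cR,\ g_j>Cy/h)\le2\exp(Ck-cky/h).
\]
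Since always $g_j\le2/h$, summing over $y$ proves the lemma.
\end{proof}

Put $G=G_\zeta$ and
\[
w=u_N+h\zeta+\sigma^2M_N(\zeta).
\]
On $\cR$ the point $w$ lies in a fixed compact subset of $\C^+$. If $Lh\le h_0$, this follows by comparing with a dyadic height in $[Lh,2Lh]$. Otherwise $h$ is bounded below and it is trivial. Let $\Gamma\subset\C^+$ be a fixed contour around this compact set, and let $B=(A-w')^{-1}$ with $w'\in\Gamma$. Then $B$ is deterministic and $\|B\|\le C$.

Let $R$ run through the matrices $G_\omega$ and $hG_\omega^2$ with $\omega\in\{i,\zeta,\zeta_1,\dots,\zeta_n\}$. For $\al$ belonging to the pair $(j,l)$ define
\begin{gather*}
g=g_j+g_l,\qquad a=\frac{g^2}{\sqrt k}+\sum_R(|R_{jl}|+|R_{lj}|),\qquad\lambda=\frac{ka}{\sqrt N},\\
b=\frac{g^2}{\sqrt k}+|(GB)_{jl}|+|(GB)_{lj}|,\qquad d=|(GB)_{jj}|+|(GB)_{ll}| .
\end{gather*}
The entries $R_{jj},R_{ll}$ are $O(g)$. Write $\Av[\,\cdot\,]=\E_\Q[\one_\cR N^{-2}\sum_\al\,\cdot\,]$. The Ward identity and Lemma \ref{l:g} give
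\begin{equation}\label{e:ward}
a+b\le\frac{Cg^2}{\sqrt h},\qquad d^2\le\frac{Cg}{h},\qquad\Av[g^qa^2]\le\frac{C_q}k,\qquad\Av[b^2]\le\frac Ck .
\end{equation}
In particular $\Av[g^q\lambda^2]\le C_qh$, and
\begin{equation}\label{e:theta}
\vartheta^2:=k\,\Av[a^2\min(1,\lambda^2)]+\sup_{w'\in\Gamma}h\,\Av[d^2]\le C .
\end{equation}

We call $\chi$ a \emph{test variable} if it is a Lipschitz function of the $y_\al$ that vanishes for $\Xi_L>c_*/4$ and satisfies
\begin{equation}\label{e:chi}
|\chi|\le C,\qquad|\partial_\al\chi|\le\frac{Cg}{k\sqrt N},\qquad\text{where }\partial_\al=\partial/\partial y_\al .
\end{equation}
By the Ward identity, the derivative bound in \eqref{e:chi} holds for $\Xi_L$, for $M_N(\zeta)$, and for $h^2\langle B'G_\omega^2G\rangle$ with $\|B'\|\le C$ and fixed nonreal $\omega$. Let $\chi_0$ be the continuous piecewise linear function of $\Xi_L$ that equals $1$ on $[0,c_*/8]$ and $0$ on $[c_*/4,\infty)$.

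\begin{proposition}\label{p:ibp}
Let
\[
\cY=\frac1{2N^{3/2}}\sum_\al v_\al\Tr\big(V_\al G(A-w)^{-1}\big)\,\partial_\al F .
\]
For every test variable $\chi$ we have $\E_\Q|\chi\cY|\le C\tau$ and
\[
\big|\E_\Q\big[\chi\,(m_A(w)-M_N(\zeta)-\cY)\big]\big|\le C\tau\vartheta+o(1).
\]
\end{proposition}

\begin{proof}
Put $\Theta_\al=\Tr V_\al GB$, so that $\langle BWG\rangle=\frac12N^{-3/2}\sum_\al y_\al\Theta_\al$. We first show that
\begin{equation}\label{e:main}
N^{-3/2}\sum_\al\big|\E_\Q\big[\chi\,(y_\al\Theta_\al-v_\al\partial_\al\Theta_\al-v_\al\Theta_\al\partial_\al F)\big]\big|\le C\tau\vartheta+Ck^{-1/2}.
\end{equation}
We have $\partial_\al G=-N^{-1/2}GV_\al G$, and $V_\al$ has zero diagonal. This gives
\begin{gather*}
|\Theta_\al|\le b,\qquad|\partial_\al\Theta_\al|\le C\frac{gd+ab}{\sqrt N},\qquad|\partial_\al^2\Theta_\al|\le C\frac{(g+a)^2(b+d)}N,\\
|\partial_\al F|\le C\tau\lambda,\qquad|\partial^2_\al F|\le C\tau h(g+a)^2\le C\tau\lambda^2 .
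\end{gather*}
In the same way, the derivatives of $g,a,b,d$ are bounded by $CN^{-1/2}$ times
\[
ga,\qquad g^2+a^2,\qquad gd+ab,\qquad gb+ad,
\]
respectively. Note that $g^2\le a\sqrt N$ and $gd\le Cb\sqrt N$.

Call $\al$ \emph{good} if $a\le c_1\sqrt N$ for some value of $y_\al$ in $[-2T,2T]$. This property does not depend on $y_\al$. Let $c_1$ be small. If $\al$ is good, Gronwall's inequality shows that each of $g$, $a$, $b$ and $b+d$ varies by at most a constant factor as $y_\al$ runs through $[-2T,2T]$. Moreover, if $\chi\ne0$ for one value of $y_\al$, then $\cR$ holds for all values, by the rank bound.

For good $\al$ we condition on the other variables. We replace $\chi$ by its value at $y_\al=0$, using \eqref{e:chi}, and apply Lemma \ref{l:ibp}. The total contribution to \eqref{e:main} is at most a constant times
\begin{align*}
&\tau k\,\Av[ab\min(1,\lambda)]+\tau\Av[\lambda gd]\\
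&\qquad+\Av[\lambda(g+a)b]+N^{-1/2}\Av[(g+a)^2(b+d)]+k^{-1}\Av[gb(1+\lambda)].
\end{align*}
By Cauchy-Schwarz and \eqref{e:ward}, the first two terms are at most $C\tau\vartheta$. In the third term use $g+a\le Cg^2/\sqrt h$, and in the fourth use $b+d\le Cg^2/\sqrt h$. Then \eqref{e:ward} bounds each of the last three terms by $Ck^{-1/2}$.

If $\al$ is not good, then $1\le Ca/\sqrt N$. We insert this factor twice in $|y_\al\Theta_\al|$ and once in each of $|\partial_\al\Theta_\al|$ and $|\Theta_\al\partial_\al F|$. The result is bounded by the third and fourth terms above. This proves \eqref{e:main}.

Next,
\[
\frac1{2N^{3/2}}\sum_\al v_\al\partial_\al\Theta_\al=-\langle\Sigma GB\rangle+O\Big(N^{-2}\sum_\al ab\Big).
\]
The error contributes $O(1/k)$. By \eqref{e:R1} and \eqref{e:ward}, replacing $\Sigma$ with $\sigma^2M_N(\zeta)$ costs $O(\sqrt{r_N/k})=o(1)$. Thus
\[
\E_\Q\Big[\chi\Big(\langle B(W+\sigma^2M_N(\zeta))G\rangle-\frac1{2N^{3/2}}\sum_\al v_\al\Theta_\al\partial_\al F\Big)\Big]=O(\tau\vartheta)+o(1),
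\]
uniformly in $w'\in\Gamma$. Apply this with the test variable $\chi/(w'-w)$ and integrate over $\Gamma$. By Cauchy's formula, $B$ is replaced by $(A-w)^{-1}$. Since $(W+\sigma^2M_N(\zeta))G=1-(A-w)G$, the first trace becomes $m_A(w)-M_N(\zeta)$. The same contour integral gives $\E_\Q|\chi\cY|\le C\tau k\sup_{w'}\Av[ab]\le C\tau$.
\end{proof}

\section{An a priori bound}\label{s:apriori}

\begin{proposition}\label{p:apriori}
If $h_0$ is small enough, then for all $L\ge1$
\[
\PP(\Xi_L>c_*/8)\le Ce^{-cL^2k^2},\qquad\PP(M_N^*>CL)\le Ce^{-cL^2k^2}.
\]
\end{proposition}

\begin{proof}
For dyadic $y\in[h,h_0]$ let $q(y)$ be the probability that $\xi(y')>c_*/8$ for some dyadic $y'\in[y,h_0]$, and put $q(2h_0)=0$. Let $z=u_N+iy$.

Apply Lemma \ref{l:del} to the projections $P_{Z_j}$, with $R=G(z)$, a small constant $\ve$, and $r=\lceil\ve^2Ny\rceil$. Except with probability $e^{-cN^2y}$, for all $j$,
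\[
\frac1N\sum_{l\in Z_j}\Im G_{ll}(z)=\frac yN\|P_{Z_j}G(z)\|_2^2\le3\big(2\ve^2\Im m_N(z)+2\ve^2+8y/\eta_0^2\big).
\]
We choose $\ve$, and then $h_0$, so that this is at most $c_*/16$ whenever $|m_N(z)|\le2$.

To control $m_N(z)-m(z)$ we use Section \ref{s:ibp} with $k$ replaced by $Ny$, with $L=2$ and $\zeta=\zeta_1=i$. Take $0\le\phi\le1$ with $\phi(M)=0$ for $|M-m(z)|\le c_*/32$ and $\phi(M)=1$ for $|M-m(z)|\ge c_*/16$. Let $\cD=m_A(w)-m_N(z)$.

On $\cR$ we have $m_A(w)=\widetilde m(w)+o(1)$ uniformly. The equation $M=\widetilde m(z+\sigma^2M)$ forces $M=m(z)$, also for real $z$ near $u$. By compactness, $|\cD|\ge c$ on $\cR\cap\{\phi>0\}$. Proposition \ref{p:ibp} with $\chi=\chi_0\overline{\cD}$ therefore gives
\[
\Q(\phi>0,\ \Xi_2\le c_*/8)\le C\tau+o(1)\le\tfrac12
\]
for a small constant $\tau>0$. Splitting $\E e^F$ over this event, over $\{\phi=0\}$ and over $\{\Xi_2>c_*/8\}$, we get
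\[
\E e^F\le\tfrac12\E e^F+1+e^{\tau(Ny)^2}q(2y).
\]
Since $\E e^F\ge e^{\tau(Ny)^2}\PP(\phi=1)$, it follows that $\PP(\phi=1)\le2e^{-\tau(Ny)^2}+2q(2y)$. Together with the first step,
\[
q(y)\le3q(2y)+3e^{-c(Ny)^2}.
\]
Iterating, $q(y)\le\sum_{n\ge0}3^{n+1}e^{-c4^n(Ny)^2}\le Ce^{-c(Ny)^2}$. This is the first bound. The second follows because $\Xi_L\le c_*/8$ implies $M_N^*\le CL$, by the monotonicity of $y|m_N(u_N+iy)|$ and the trivial bound $|m_N(u_N+iy)|\le1/y$.
\end{proof}

\section{The Stieltjes transform under a tilted measure}\label{s:tilt}

For $f\in\F$ let $\Q_f$ be the measure $\Q$ of Section \ref{s:ibp} with $F=k^2\ell_f(M_N)$. We have $|\ell_f(M_N)|\le C(1+M_N^*)$, so Proposition \ref{p:apriori} gives $\E(d\Q_{sf}/d\PP)^2\le e^{Ck^2}$ for $0\le s\le1$. Hence, for every event $\mathcal B$,
\begin{equation}\label{e:transfer}
\Q_{sf}(\mathcal B)\le e^{Ck^2}\,\PP(\mathcal B)^{1/2}.
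\end{equation}
In particular $M_N^*$ is bounded in $L^2(\Q_{sf})$, and we can fix $L$ so large that $\Q_{sf}(\Xi_L>c_*/8)\to0$. By \eqref{e:r}, the exceptional event of Lemma \ref{l:del} with $r=r_N$ also has vanishing $\Q_{sf}$-probability.

\begin{proposition}\label{p:tilt}
Let $f$ be admissible, $K\subset\C^+$ compact and $\ve>0$. If $T$ is large enough, then for every regular sequence and every $s\in[0,1]$,
\[
\Q_{sf}\Big(\sup_K|M_N-M_{sf}|>\ve\Big)\to0 .
\]
\end{proposition}

\begin{proof}
Fix $\zeta\in\C^+$. In Steps 1--3 we write $f$ for $sf$; the constants are uniform in $s$. ``With high probability'' means with $\Q_f$-probability tending to one. Lemma \ref{l:del} is always used with $r=r_N$.

\emph{Step 1: $\vartheta\to0$.} Let $R$ be one of the matrices in the definition of $a$, or its adjoint. On $\cR$ we have $\|R\|_2^2\le CN/h$, $\|R\|\le C/h$ and $\|(1-\Pi)R\|_2^2\le CN/\eta_0^2$. So for any family of $e^{o(N)}$ projections of rank $o(N)$, Lemma \ref{l:del} with arbitrarily small parameter gives
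\begin{equation}\label{e:small}
\E_{\Q_f}\Big[\one_\cR\frac hN\sum_j\max_i|P_iR\ee_j|^2\Big]\to0 .
\end{equation}
Taking $R=G^*$ and the projections onto the vectors $B\ee_j$, we get $h\,\Av[d^2]\to0$, uniformly in $w'$.

In the first term of \eqref{e:theta} we may treat the summands of $a$ separately. The summand $g^2/\sqrt k$ contributes $O(h)$. Each $R$ contributes at most a constant times the expectation on $\cR$ of
\[
\frac hN\sum_{j,l}|R_{lj}|^2\min\big(1,k^2|R_{lj}|^2/N\big).
\]
Let $n_0=\lceil\sqrt{kN}\rceil=o(N)$. The $n_0$ largest entries of the columns contribute $o(1)$, by \eqref{e:small} applied to all coordinate projections of rank $n_0$. The other entries satisfy $|R_{lj}|^2\le Cg_j/(hn_0)$, and they contribute $O(k/n_0)=o(1)$ by Lemma \ref{l:g}.

\emph{Step 2: computation of $\cY$.} Let $\Phi=f'((H-u_N)/h)$. Up to an additive constant $F=k\Tr f((H-u_N)/h)$, so $\partial_\al F=\sqrt N\Tr V_\al\Phi$. Put $B_w=(A-w)^{-1}$ and $\iota=\Im M_N(\zeta)$. Since $\Im w\ge\sigma^2\iota$ and $|f'(x)|\le C'/(1+x^2)$,
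\begin{equation}\label{e:norms}
\|B_w\|\le\frac{C'}\iota,\qquad\|G\|_2^2\le\frac{C'N\iota}h,\qquad\|\Phi\|_2^2\le C'k\iota .
\end{equation}
In particular $\cY$ and $\langle B_w\Phi G\rangle$ are bounded by $C'$.

With $J=\operatorname{diag}(1_N,-1_N)$ we have $\sum_\al V_\al\Tr(V_\al\Phi)=\Phi-J\Phi J$. Only the frozen $\al$ have $v_\al\neq v_T/\beta$. Hence, with high probability,
\[
\Big|\cY-\frac{v_T}\beta\langle B_w(\Phi-J\Phi J)G\rangle\Big|\le\frac{C'}N\|GB_w\|_2\Big(\sum_j|P_{Z_j}\Phi\ee_j|^2\Big)^{1/2}\le C'\ve_T+o(1),
\]
by Lemma \ref{l:del} and \eqref{e:norms}.

Now $JHJ=-H$. In case (H), $f'$ is odd and $J\Phi J=-\Phi$. In case (B), with $t=u_N/h\to\infty$,
\[
\frac{|f'(-x-2t)|}{|x-\zeta|}\le\frac Ct\Big(\frac1{1+x^2}+\frac1{1+(x+2t)^2}\Big).
\]
By the symmetry of the spectrum, both terms in the bracket have $\mu_N$-integral $2\Im M_N(i)$. So $\langle B_wJ\Phi JG\rangle=O(1/t)$. In both cases
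\[
\Big|\cY-\frac{v_T}{2\gamma}\langle B_w\Phi G\rangle\Big|\le C_1'\ve_T
\]
with high probability. Put
\[
\cD=m_A(w)-M_N(\zeta)-\frac{v_T}{2\gamma}\langle B_w\Phi G\rangle,\qquad\chi=\chi_0\,\overline{\cD}\,(|\cD|-2C_1'\ve_T)_+ .
\]
Since $\Phi=-h^2\sum c_aG_{\omega_a}^2$, $\chi$ is a test variable. Proposition \ref{p:ibp} and Step 1 give
\[
2C_1'\ve_T\,\E_{\Q_f}|\chi|\le\E_{\Q_f}[\chi\cD]\le C_1'\ve_T\,\E_{\Q_f}|\chi|+o(1).
\]
So $\E_{\Q_f}|\chi|\to0$, and $|\cD|\le3C_1'\ve_T$ with high probability.

\emph{Step 3: removal of $A$.} By Step 2, $|\widetilde m(w)-M_N(\zeta)|\le C'$ with high probability. Also $|w+1/\widetilde m(w)|\le\varsigma$. If $|w|$ were large, $M_N(\zeta)$ would be large and $\widetilde m(w)$ small. If $|w|$ and $\varsigma$ were small, $M_N(\zeta)$ would be bounded and $\widetilde m(w)$ large. So for large $T$, with high probability,
\begin{equation}\label{e:wb}
c'\le|w|\le C',\qquad|M_N(\zeta)|\le C' .
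\end{equation}
By regularity, $P_0=\one(|A|>2\varsigma+1/T)$ has rank $o(N)$. Lemma \ref{l:del} gives $\|P_0\Phi\|_2^2/k\to0$ in probability, so $\langle(B_w+1/w)P_0\Phi G\rangle\to0$ in probability. By \eqref{e:wb}, $\|(B_w+1/w)(1-P_0)\|\le C'(\varsigma+1/T)$. We may thus replace both $B_w$ and $m_A(w)$ by $-1/w$ in $\cD$. Multiply by $-w$ and use $\langle\Phi G\rangle=\cL_fM_N(\zeta)$ and \eqref{e:pT}. With high probability,
\begin{equation}\label{e:approx}
\Big|1+(u+M_N(\zeta))M_N(\zeta)-\frac1{2\gamma}\cL_fM_N(\zeta)\Big|\le\ve_T',
\end{equation}
where $\ve_T'\to0$ as $T\to\infty$, and $\ve_T'$ depends neither on $s$ nor on the sequence.

\emph{Step 4.} The analytic functions $M$ on $\C^+$ with $\Im M\ge0$ and $|M(i)|\le C'$ form a compact set. The left side of \eqref{e:loop} for $sf$ is continuous in $(s,M)$. By Lemma \ref{l:uniq}, there are therefore $\ve'>0$ and finitely many points $\zeta$ with the following property: if that left side has modulus at most $\ve'$ at these points, then $\sup_K|M-M_{sf}|\le\ve$. These choices do not involve $T$. We conclude by \eqref{e:wb} at $\zeta=i$ and \eqref{e:approx}.
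\end{proof}

\section{Deviations of the Stieltjes transform: Proof of Theorems \ref{t:law} and \ref{t:rate}}

We return to the original matrix $X$ and its unconditional law.

\begin{proposition}\label{p:final}
Let $\delta_N\to0$ and let $f$ be admissible.
\begin{itemize}
\item[(a)] For each $L$ there is $L'$ such that $\PP(M_N^*>L',\ \K_N\le\delta_N)\le e^{-Lk^2}$ for large $N$.
\item[(b)] For every $t\in\R$,
\[
\limsup k^{-2}\log\PP(\ell_f(M_N)\ge t,\ \K_N\le\delta_N)\le-t+D(f)/(4\gamma).
\]
\item[(c)] For every $\delta>0$ and every neighbourhood $U$ of $M_f$ in the topology of locally uniform convergence,
\[
\liminf k^{-2}\log\PP(M_N\in U,\ \K_N\le\delta)\ge-D(f)/(4\gamma).
\]
\end{itemize}
\end{proposition}

\begin{proof}
Let $\ve>0$. Consider first a regular sequence with $T$ large, and denote its law by $\widetilde\PP$. By Proposition \ref{p:tilt}, the $L^2$ bound on $M_N^*$, and \eqref{e:D},
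\begin{equation}\label{e:lap}
k^{-2}\log\widetilde\E e^{k^2\ell_f(M_N)}=\int_0^1\E_{\Q_{sf}}\ell_f(M_N)\,ds\in\Big[\frac{D(f)}{4\gamma}-\ve,\frac{D(f)}{4\gamma}+\ve\Big]
\end{equation}
for large $N$. Markov's inequality gives (b) for $\widetilde\PP$, up to $\ve$. For (c), shrink $U$ so that $\ell_f\le D(f)/(2\gamma)+\ve$ on $U$. For large $T$ we have $\Q_f(M_N\in U)\to1$. By Lemmas \ref{l:conc} and \ref{l:mean}, $\widetilde\PP(\K_N>\delta)\le e^{-cN^2}$, so $\Q_f(\K_N>\delta)\to0$ by \eqref{e:transfer}. Undoing the tilt with \eqref{e:lap} gives (c) for $\widetilde\PP$, up to $2\ve$. Statement (a) for $\widetilde\PP$ is Proposition \ref{p:apriori}, with one fixed $T$.

On $\Omega$, passing from $\widetilde X$ to $X$ changes $M_N(\zeta)$ by $O(r_N/(k\Im\zeta))$ and $\K_N$ by $O(r_N/N)$. Both tend to zero. Also $k^{-2}\log\PP(\Omega^c)\to-\infty$. It remains to see that only regular sequences matter.

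Suppose that along a sequence of conditionings in $\Omega$ the event $\{\K_N\le\delta_N\}$ has conditional probability $e^{-o(N^2)}$. Lemma \ref{l:conc} then forces $\widetilde\E m_N\to m$, and the sequence is regular by Lemma \ref{l:mean}.

If (a) or (b) fails along a subsequence, choose for each $N$ a conditioning in $\Omega$ under which the event is at least as likely as its intersection with $\Omega$ is under $\PP$. This probability is at least $e^{-O(k^2)}$. So the sequence is regular, and for small $\ve$ this contradicts the first paragraph.

For (c), use the global law to choose $\delta_N\to0$ with $\PP(\K_N\le\delta_N)\to1$. The conditionings in $\Omega$ that give this event probability at least $\frac12$ have total probability tending to one. Every sequence of them is regular, so the lower bound of the first paragraph holds uniformly over them. Integrate, and let $\ve\to0$.
\end{proof}

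\begin{proof}[Proof of Theorem \ref{t:rate}]
Let $z=\sqrt\theta$, so $h=\Im z$. The event in the theorem is $\mathcal B=\{|m_N(z)-m(z)|\ge\ve\}$. Since $(\Re z)^2=E+h^2$, we may pass to a subsequence along which $\Re z\to u\le\sqrt{4-\kappa}$ and one of two cases occurs. In each case we define $f$ in terms of a parameter $t\in\C$.

If $\Re z/h\to\infty$, we are in case (B) with $u_N=\Re z$. Put $\zeta_0=i$, $\varpi=0$ and $f(x)=\Im\frac t{x-i}$.

If $z/h\to\zeta_0$, we are in case (H), and $\Im\zeta_0=1$. Put $\varpi=\zeta_0^{-2}$, and let $f$ be the even part of $\Im\frac t{x-\zeta_0}$, that is, $f(x)=\frac12\Im\big(\frac t{x-\zeta_0}+\frac{\bar t}{x+\bar\zeta_0}\big)$.

In both cases $|\varpi|=\lim\sin^2(\frac12\arg\theta)$. Put $Y=M_N(\zeta_0)-m(u)$. Then $m_N(z)-m(z)=Y+o(1)$ whenever $M_N(i)$ stays bounded. Direct computation, using $M_N(-\bar\zeta)=-\overline{M_N(\zeta)}$ in case (H), gives
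\[
\ell_f(M_N)=2\Im(tY),\qquad M_f(\zeta_0)-m(u)=\frac{i(\bar t-\varpi t)}{8\beta},\qquad\frac{D(f)}{4\gamma}=\frac{|t|^2-\Re(\varpi t^2)}{8\beta}.
\]
Since $|\Psi_f|\le|t|$ on $\R$, the function $f$ is admissible for $|t|<\beta\sqrt\kappa$. This covers $|t|$ near $t_0=8\beta\ve/(1+|\varpi|)$.

Let $\ve'<\ve''<\ve$. The set $\{|Y|\ge\ve''\}$ is covered by finitely many half planes $\{2\Im(tY)\ge2t_0\ve'\}$ with $|t|=t_0$. Apply Proposition \ref{p:final}(a),(b) and let $\ve'\uparrow\ve$. For any $\delta_N\to0$ we get
\begin{equation}\label{e:up}
\limsup k^{-2}\log\PP(\mathcal B,\ \K_N\le\delta_N)\le-2t_0\ve+\frac{t_0^2(1+|\varpi|)}{8\beta}=-\frac{8\beta\ve^2}{1+|\varpi|}.
\end{equation}
This bound does not use \eqref{e:G}. Under \eqref{e:G} we can choose $\delta_N\to0$ with $k^{-2}\log\PP(\K_N>\delta_N)\to-\infty$, and the upper bound follows.

For the lower bound take $t$ with $\varpi t^2\le0$ and $|t|$ slightly larger than $t_0$. Then $|M_f(\zeta_0)-m(u)|=|t|(1+|\varpi|)/(8\beta)>\ve$. Apply Proposition \ref{p:final}(c) and let $|t|\downarrow t_0$.
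\end{proof}

\begin{proof}[Proof of Theorem \ref{t:law}]
Suppose that no $C,\delta$ work. Then for every $n$ there are $N$ and $\theta$ with
\[
\PP(\mathcal B,\ \K_N\le1/n)>ne^{-3\ve^2k^2}.
\]
This forces $k\to\infty$. The event is not empty, so $\ve\le\pi/(nh)$ and $h\to0$. Along a subsequence we obtain a contradiction with \eqref{e:up}, because $8\beta/(1+|\varpi|)\ge4$. The last assertion is Theorem \ref{t:range}(a) with $k=\sqrt N$, which is proved independently in Section \ref{s:range}.
\end{proof}

\section{The density of states: Proof of Theorem \ref{t:ldp}}\label{s:ldp}

We follow the scheme of the G\"artner-Ellis theorem \cite[Section 4.5]{DZ}. Convergence in $\mathcal M$ is equivalent to convergence of the integrals of all $p_\zeta$. For admissible $f$ let $\mu_f$ be the measure with density $\frac2\pi\Im M_f$, so that $\int p_\zeta\,d\mu_f=2\Im M_f(\zeta)$. Let $I_0\le I$ be defined as in \eqref{e:I}, but with the supremum restricted to admissible $f\in\F_0$.

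\begin{lemma}\label{l:dense}
We have $I_0=I$. If $I(\mu)<\infty$, there are admissible $g_n\in\F_0$ with $\mu_{g_n}\to\mu$ and $\limsup D(g_n)/(4\gamma)\le I(\mu)$.
\end{lemma}

\begin{proof}
Assume $I_0(\mu)<\infty$ and fix $y>0$. For $f\in\F_0$ let $f^y$ be its Poisson smoothing, which replaces each $p_\zeta$ by $p_{\zeta+iy}$. Then $D(f^y)\le D(f)$, and by \eqref{e:D}
\begin{equation}\label{e:sm}
\Im\Psi_{f^y}(x)=D(f,p_{x+iy}),\qquad|D(f,p_{x+iy})|\le D(f)^{1/2}/(2y).
\end{equation}
So $\pm f^y$ are admissible if $D(f)\le cy^2$ and, in case (H), $f$ is even. Hence the linear functional $f\mapsto\int f^y\,d(\mu-\varrho)$ is bounded with respect to $D^{1/2}$; in case (H) it vanishes on odd $f$. It therefore equals $D(\psi,\cdot)$ for some $\psi$ in the Hilbert completion of $\F_0$.

Choose $f_n\in\F_0$ converging to $\psi$, even in case (H). Fix $0<t<1$ and put $g_n=2\gamma tf_n^y$. By \eqref{e:sm}, $\frac2\pi\Im M_{g_n}(x)$ converges uniformly on $\R$ to
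\begin{equation}\label{e:dens}
(1-t)\varrho+\frac t\pi\int p_{x+2iy}\,d\mu\ \ge\ (1-t)\varrho .
\end{equation}
So $g_n$ is admissible for large $n$. Testing with $g_n$ gives $I_0(\mu)\ge\gamma(2t-t^2)D(\psi)$. Letting $t\uparrow1$, we obtain for every $f\in\F_0$
\[
I_0(\mu)\ge\gamma D(\psi)\ge D(\psi,f)-\frac{D(f)}{4\gamma}=\int f^y\,d(\mu-\varrho)-\frac{D(f)}{4\gamma}.
\]
Letting $y\downarrow0$ gives $I_0(\mu)\ge I(\mu)$. Finally, $\limsup D(g_n)/(4\gamma)\le\gamma D(\psi)\le I(\mu)$, and the measure with density \eqref{e:dens} tends to $\mu$ as $t\uparrow1$ and $y\downarrow0$. A diagonal sequence completes the proof.
\end{proof}

The lower bound in Theorem \ref{t:ldp} follows from Lemma \ref{l:dense} and Proposition \ref{p:final}(c).

For the upper bound it suffices, by a diagonal argument, to replace $\delta'$ by an arbitrary sequence $\delta_N\to0$. If $M_N^*\le L'$, then $\mu_N$ lies in the set
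\[
\mathcal M_{L'}=\Big\{\mu:\int p_{iy}\,d\mu\le2L'\text{ for all }y\ge1\Big\}.
\]
This set is compact, because $(1+x^2)^{-1}\le2p_{iy}(x)/y$ for $|x|\ge y$. By Proposition \ref{p:final}(a) we need only treat $\mathcal C\cap\mathcal M_{L'}$. Let $t<\inf_{\mathcal C}I$. Since $I=I_0$, this compact set is covered by finitely many open sets $\{\int f\,d(\mu-\varrho)>t+D(f)/(4\gamma)\}$ with $f\in\F_0$ admissible. By Proposition \ref{p:final}(b), each of them contributes at most $e^{-(t-o(1))k^2}$. This proves Theorem \ref{t:ldp}.

\medskip

We now verify \eqref{e:s1}. In case (H), $s_1\ge k^2/N^2$ means that $\mu_N$ lies in the closed set $\{\mu((-1,1))=0\}$. Let $f(x)=-\sqrt{(1-x^2)_+}$. On this set $\int f\,d(\mu-\varrho)=1$. In terms of the Bessel function $J_1$, $D(f)=\int_0^\infty J_1(\xi)^2\xi^{-1}d\xi=\frac12$. Riemann sums for the Poisson integral of $f$ at small heights give $f_n\in\F_0$ with $\sup_x(1+x^2)|f_n-f|\to0$ and $\limsup D(f_n)\le\frac12$. Testing \eqref{e:I} with $4\gamma f_n$ gives $I(\mu)\ge2\gamma=\beta/2$.

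\section{The range of universality: Proof of Theorem \ref{t:range}}\label{s:range}

\emph{The equivalence.} Under \eqref{e:G}, Theorem \ref{t:ldp} is the large deviation principle. Conversely, assume the principle for all sequences of type (B). Fix $\ve,L>0$. Since $D(p_{iL})=1/(4L^2)$, we have $I(\mu)\ge8\beta\ve^2L^2$ whenever $\int p_{iL}\,d(\mu-\varrho)\le-2\ve$. As $u_N$ is arbitrary, for large $N$
\[
\sup_{\ve\le x\le2-\ve}\PP\big(\Im m_N(x+iLh)\le\Im m(x)-\ve\big)\le e^{-\ve^2L^2k^2}.
\]
By Fubini's theorem and Markov's inequality, except with probability $2\ve^{-1}e^{-\ve^2L^2k^2}$, the points $x\in[\ve,2-\ve]$ at which this deficiency occurs have measure at most $\ve$. The even probability densities $\pi^{-1}\Im m_N(\cdot+iLh)$ and $\pi^{-1}\Im m$ are then within $C\ve$ in $L^1$. Since $Lh\to0$ and the semicircle density is bounded, $\K_N\le C\ve+o(1)$. As $\ve$ and $L$ are arbitrary, \eqref{e:G} follows.

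\medskip

\emph{The sufficient conditions.} Write $x=x_{11}$. In each of the three cases,
\begin{equation}\label{e:tail}
h^{-2}\,\E\big[e^{Lh^2\min(N,|x|^2)};\,|x|>1/h\big]\to0\qquad\text{for every }L .
\end{equation}
In case (a) the exponential is bounded and $h^{-2}\PP(|x|>1/h)\to0$. In case (b) the exponential is $N^{o(1)}$ and $h^{-2}\PP(|x|>1/h)\le Ch^{q-2}\le N^{-c}$. In case (c) the exponent is at most $Lh^2N^{1-a/2}|x|^a=o(1)|x|^a$.

Given $\ve>0$, take $T$ with $\E[|x|^2;|x|>T]<\ve/2$. Put
\[
\Lambda=\sum_{i,j}\min(N,|x_{ij}|^2)\,\one(|x_{ij}|>T).
\]
By \eqref{e:tail} and dominated convergence on $\{|x|\le1/h\}$, we have $\log\E e^{Lh^2\Lambda}\le L\ve k^2/2$ for large $N$. So $\PP(\Lambda>\ve N^2)\le e^{-L\ve k^2/2}$, for every $L$.

Let $X'$ be the matrix obtained by centering the entries $x_{ij}\one(|x_{ij}|\le T)$. If $\Lambda\le\ve N^2$, then $(X-X')/\sqrt N$ is the sum of a matrix of rank at most $\ve N+1$ and a matrix with squared Hilbert-Schmidt norm at most $\ve N$. The matrix $X'$ satisfies the global law, with a variance within $C\ve$ of one, except with probability $e^{-cN^2}$. This follows from Lemma \ref{l:conc}, whose proof uses only that the entries are independent, bounded by $3T$ and of variance at most $3/2$. For small $\ve$, the rank inequality and the Hoffman-Wielandt inequality now give $\K_N\le\delta$. This proves \eqref{e:G}.

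\medskip

\emph{The necessary condition.} Let $q_N=\PP(|x|>5\sqrt N)$, so $Nq_N\to0$. The probability that the entries exceeding $5\sqrt N$ occupy exactly the positions of a permutation is
\[
N!\,q_N^N(1-q_N)^{N^2-N}\ge(Nq_N/3)^N
\]
for large $N$. These entries form a part of $X_N$ whose singular values all exceed $5$. With conditional probability at least $\frac12$, the rest of $X_N$ has squared Hilbert-Schmidt norm at most $2N$, and hence at most $8N/25$ singular values above $5/2$. Then at least $17N/25$ singular values of $X_N$ are at least $5/2$. Therefore
\[
\PP(\K_N>1/2)\ge\tfrac12(Nq_N/3)^N .
\]
Since $\log(Nq_N)\to-\infty$, condition \eqref{e:G} implies \eqref{e:nec}. \qed

\begin{thebibliography}{99}

\bibitem{Agg} A. Aggarwal, Bulk universality for generalized Wigner matrices with few moments, arXiv:1612.00421.

\bibitem{AEK} O. Ajanki, L. Erd\H os, T. Kr\"uger, Local semicircle law with imprimitive variance matrix, arXiv:1311.2016.

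\bibitem{BAG} G. Ben Arous, A. Guionnet, Large deviations for Wigner's law and Voiculescu's non-commutative entropy, Probab. Theory Related Fields 108 (1997).

\bibitem{BC} C. Bordenave, P. Caputo, A large deviation principle for Wigner matrices without Gaussian tails, Ann. Probab. 42 (2014).

\bibitem{BLM} S. Boucheron, G. Lugosi, P. Massart, Concentration inequalities using the entropy method, Ann. Probab. 31 (2003).

\bibitem{BH} P. Bourgade, J. Huang, Loop equations characterize random matrix statistics, arXiv:2607.07617.

\bibitem{BLZ} P. Bourgade, P. Lopatto, O. Zeitouni, Optimal rigidity and maximum of the characteristic polynomial of Wigner matrices, arXiv:2312.13335.

\bibitem{BMP} P. Bourgade, K. Mody, M. Pain, Optimal local law and central limit theorem for $\beta$-ensembles, Comm. Math. Phys. 390 (2022).

\bibitem{BYY} P. Bourgade, H.-T. Yau, J. Yin, Local circular law for random matrices, Probab. Theory Related Fields 159 (2014).

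\bibitem{CMS} C. Cacciapuoti, A. Maltsev, B. Schlein, Local Marchenko-Pastur law at the hard edge of sample covariance matrices, arXiv:1206.1730.

\bibitem{DZ} A. Dembo, O. Zeitouni, Large Deviations Techniques and Applications, 2nd ed., Springer, 1998.

\bibitem{Ed} A. Edelman, Eigenvalues and condition numbers of random matrices, SIAM J. Matrix Anal. Appl. 9 (1988).

\bibitem{FP} M. Fernandez V, A. R. Polavarapu, Intermediate singular values of random matrices under second-moment and anti-concentration assumptions, arXiv:2608.30722.

\bibitem{GNT} F. G\"otze, A. Naumov, A. Tikhomirov, Local semicircle law under fourth moment condition, arXiv:1904.08723.

\bibitem{Gr} B. Groux, Asymptotic freeness for rectangular random matrices and large deviations for sample covariance matrices with sub-Gaussian tails, Electron. J. Probab. 22 (2017).

\bibitem{HP} F. Hiai, D. Petz, Eigenvalue density of the Wishart matrix and large deviations, Infin. Dimens. Anal. Quantum Probab. Relat. Top. 1 (1998).

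\bibitem{HV} D. Holcomb, B. Valk\'o, Large deviations for the Sine$_\beta$ and Sch$_\tau$ processes, Probab. Theory Related Fields 163 (2015).

\bibitem{Jo} K. Johansson, On fluctuations of eigenvalues of random Hermitian matrices, Duke Math. J. 91 (1998).

\bibitem{KM} A. Kafetzopoulos, A. Maltsev, Local Marchenko-Pastur law at the hard edge of the sample covariance ensemble, arXiv:2206.01971.

\bibitem{KKP} A. Khorunzhy, B. Khoruzhenko, L. Pastur, Asymptotic properties of large random matrices with independent entries, J. Math. Phys. 37 (1996).

\bibitem{MP} V. A. Marchenko, L. A. Pastur, Distribution of eigenvalues for some sets of random matrices, Mat. Sb. 72 (1967).

\bibitem{Pa} L. A. Pastur, On the spectrum of random matrices, Theoret. and Math. Phys. 10 (1972).

\bibitem{RV08} M. Rudelson, R. Vershynin, The Littlewood-Offord problem and invertibility of random matrices, Adv. Math. 218 (2008).

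\bibitem{RV13} M. Rudelson, R. Vershynin, Hanson-Wright inequality and sub-gaussian concentration, Electron. Commun. Probab. 18 (2013).

\bibitem{Sz} S. J. Szarek, Condition numbers of random matrices, J. Complexity 7 (1991).

\bibitem{Wei} F. Wei, Upper bound for intermediate singular values of random matrices, J. Math. Anal. Appl. 445 (2017).

\end{thebibliography}

\end{document}
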